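\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Singular solutions of fully nonlinear uniformly elliptic equations in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Viscosity solutions of uniformly elliptic equations $F(D^2u)=0$ are $C^2$ in dimension two. The Cartan isoparametric cubic gives counterexamples in dimensions five and higher. We settle the four-dimensional case. We construct a solution in $\R^4$ that is homogeneous of degree less than two, so its Hessian is unbounded, and a solution that is $C^{1,1}$ but not $C^2$. In the unit ball both solve equations with $C^\infty$ operators. The construction uses the Hopf fibration and a logarithmic correction.
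\end{abstract}

\section{Introduction}

A function $F$ on real symmetric $n\times n$ matrices is \emph{uniformly elliptic} if, for some $0<\lambda\le\Lambda$,
\[
\lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N\qquad\text{for all $M$ and all $N\ge0$.}
\]
Equivalently, $F$ is Lipschitz and $\lambda I\le DF\le\Lambda I$ almost everywhere. The basic regularity question for
\begin{equation}\label{eq:main}
F(D^2u)=0
\end{equation}
is whether its viscosity solutions are $C^2$.

\subsection*{Previous results}

Solutions are always $C^{1,\alpha}$ for some $\alpha>0$. They are $C^{2,\alpha}$ if $n=2$, by Nirenberg's theorem \cite{Nir}, or if $F$ is convex or concave, by the Evans--Krylov theorem; see \cite{CC}.

Nadirashvili and Vl\u adu\c t found the first nonclassical solution, in dimension $12$ \cite{NV1}, and then one with unbounded Hessian \cite{NV2}. Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV} lowered the dimension to $5$ with the function $P_5(x)/|x|$, where $P_5$ is Cartan's cubic solution of the eiconal equation $|\nabla P|^2=9|x|^4$. Solutions with unbounded Hessian in dimension $5$ followed in \cite{NV3}. Tkachev \cite{T} identified cubic solutions of the eiconal equation with cubic Jordan algebras, and this algebraic approach to singular solutions is developed in \cite{Book}. Recently Chu \cite{Chu} obtained a nonclassical solution from every simple Euclidean Jordan algebra of rank at least three. The smallest dimension in that family is again $5$.

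These constructions cannot reach dimension four. By a theorem of Nadirashvili and Vl\u adu\c t \cite{NV4}, a solution in $\R^4$ that is homogeneous of degree two and real analytic away from the origin is a quadratic polynomial. The regularity question has remained open in dimensions three and four; see \cite{Chu} for its status in November 2026.

\subsection*{The new result}

Write $x=(z,w)\in\C^2=\R^4$.

\begin{theorem}\label{thm:main}
There are $\delta_0\in(0,1)$ and a real homogeneous polynomial $W$ on $\R^4$, of some degree $2k$, such that the following holds for $U=W/|x|^{2k-2}$ and every $\delta\in(0,\delta_0)$.
\begin{enumerate}
\item[(a)] The function
\[
u(x)=|x|^{-\delta}\Big(U(x)-\frac2\delta\im(z\bar w)\Big),\qquad u(0)=0,
\]
is a viscosity solution of \eqref{eq:main} in the unit ball of $\R^4$, for a uniformly elliptic $F\in C^\infty$. It is homogeneous of degree $2-\delta$, and $|D^2u(x)|$ is comparable to $|x|^{-\delta}$. It also solves, in all of $\R^4$, a uniformly elliptic equation whose operator is positively $1$-homogeneous and smooth away from $0$.
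\item[(b)] The function
\[
u(x)=U\big(|x|^{i\delta}z,\,w\big)-\frac2\delta\re\big(|x|^{i\delta}z\bar w\big),\qquad u(0)=0,
\]
is a viscosity solution of \eqref{eq:main} in $\R^4$, for a uniformly elliptic $F\in C^\infty$. Its Hessian is bounded, but it is not twice differentiable at $0$.
\end{enumerate}
\end{theorem}

Viscosity solutions of the Dirichlet problem are unique \cite[Chapter~5]{CC}, so (a) has the following consequence.

\begin{corollary}
In the unit ball of $\R^4$ there is a Dirichlet problem for \eqref{eq:main}, with smooth uniformly elliptic $F$ and polynomial boundary data, whose viscosity solution is not in $C^{1,1}_{\rm loc}$. In particular it has no classical solution.
\end{corollary}

Both solutions are real analytic away from the origin. The one in (b) satisfies $u(\kappa x)=\kappa^2u(x)$ for $\kappa=e^{2\pi/\delta}$. Hence the rigidity theorem of \cite{NV4} fails if the degree is lowered slightly, and it also fails if homogeneity is weakened to discrete homogeneity. We do not settle dimension three, and we do not determine how large $\delta$ can be.

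\subsection*{Outline}

We use the criterion of \cite{NV1}: a function solves some uniformly elliptic equation if the differences of its Hessians are uniformly indefinite. Most of the work goes into finding a function $U+B\log|x|$ with this property, where $U$ is $2$-homogeneous and $B=2\im(z\bar w)$.

In Section~\ref{sec:quartic} we show that an explicit quartic divided by $|x|^2$ has the required property, except along four Hopf circles. In Section~\ref{sec:turn} we slowly rotate its cubic term near these circles. In Section~\ref{sec:cap} we add a small multiple of the logarithmic term. Because of the rotation, the sum solves an elliptic equation with constant coefficients near each circle, and this removes the degeneracy. Section~\ref{sec:power} replaces the logarithm by a power or a spiral, and Section~\ref{sec:operator} constructs $F$.

The device of adding a large indefinite quadratic form and dividing by $|x|^\delta$ comes from \cite{NV2} (see also \cite[Corollary~1.1]{NTV}). There it required doubling the dimension. The proof of Theorem~\ref{thm:main} below is self-contained.

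\section{Good pairs}\label{sec:good}

Let $\cS$ be the space of real quadratic forms on $\R^4$, identified with symmetric matrices, with inner product $\tr(MN)$. Put $Hf=\frac12D^2f$, so that $HM=M$ for $M\in\cS$. Subscripts $z,\bar z,w,\bar w$ denote Wirtinger derivatives. Every $M\in\cS$ is uniquely the sum of a Hermitian form and $\re Q$, where $Q$ is the complex quadratic form
\[
Q=M_{zz}z^2+2M_{zw}zw+M_{ww}w^2 .
\]
The Hermitian forms are spanned by
\[
X_0=|z|^2+|w|^2,\quad X_1=|w|^2-|z|^2,\quad X_2=2\re(z\bar w),\quad X_3=2\im(z\bar w).
\]
Set
\[
B=X_3,\qquad \cN=\{B=0\}=\{e^{it}(p,q):\ p,q,t\in\R\}.
\]
Call $M\in\cS$ \emph{mixed} if it takes both signs on $\cN$. If $M$ is mixed, then $M+tB$ is indefinite for every $t\in\R$.

Let $\cC\subset\cS$ be an open set invariant under multiplication by nonzero reals, and let $K$ be a $C^1$ map from a manifold to $\cS$. A pair of points $(x,y)$ is \emph{$\cC$-good} for $K$ if
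\begin{itemize}
\item $x\ne y$ and $K(x)-K(y)\in\cC$, or
\item $x=y$ and $dK_x(v)\in\cC$ for every tangent vector $v\neq0$.
\end{itemize}
The word \emph{good} alone refers to the set of mixed forms.

\begin{lemma}\label{lem:stable}
Let $(x,y)$ be $\cC$-good for $K$, and let $(x_j,y_j)\to(x,y)$. Suppose that $K_j\to K$ uniformly near $x$ and $y$, and in $C^1$ near $x$ if $x=y$. Then $(x_j,y_j)$ is $\cC$-good for $K_j$ for large $j$. In particular, if all pairs in a compact set are $\cC$-good, they remain so after a $C^1$-small perturbation of $K$.
\end{lemma}

\begin{proof}
If $x\neq y$, this follows because $\cC$ is open. Let $x=y$ and work in a chart. Consider the quotients $(K_j(x_j)-K_j(y_j))/|x_j-y_j|$ when $x_j\ne y_j$, and the forms $d(K_j)_{x_j}(v_j)$ with $|v_j|=1$ when $x_j=y_j$. Every subsequence of these has a further subsequence converging to $dK_x(v)\in\cC$ for some unit vector $v$.
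\end{proof}

Let $\PP=S^3/\{\pm1\}$ be the space of real lines in $\R^4$. If $f$ is even and $2$-homogeneous, then $Hf$ is a map on $\PP$. The next three sections prove the following statement.

\begin{proposition}\label{prop:log}
There is a function $U=W/|x|^{2k-2}$, with $W$ a homogeneous polynomial of degree $2k$, such that every pair in $\PP\times\PP$ is good for
\[
K=H\big(U+B\log|x|\big)\big|_{S^3}.
\]
\end{proposition}

\section{A quartic with four degenerate circles}\label{sec:quartic}

Let $m=(X_1,X_2,X_3)/X_0$ be the Hopf map $\C^2\setminus\{0\}\to S^2$, and put
\[
u_0=\frac{X_1^2-X_2^2}{2X_0}.
\]
Let $Z_1,\dots,Z_4\subset\PP$ be the fibres of $m$ over the four points $(\pm1,\pm1,0)/\sqrt2$, and let $Z$ be their union.

\begin{proposition}\label{prop:quartic}
Every pair outside $\bigcup_j Z_j\times Z_j$ is good for $Hu_0$.
\end{proposition}

\subsection*{The Hessian of $u_0$}

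Let $\Gamma=\operatorname{diag}(1,-1,0)$, and write $\Gamma[v]=\langle\Gamma v,v\rangle$. Then $u_0=\frac12X_0\Gamma[m]$. Fix $x\in S^3$ and put $n=m(x)$. Since $|m|=|n|=1$, for every real $\lambda$ we have
\[
u_0=P_\lambda+\tfrac12X_0\,(\Gamma-\lambda)[m-n],\qquad
P_\lambda=\big(\lambda-\tfrac12\Gamma[n]\big)X_0+\sum_{i=1}^3\big((\Gamma-\lambda)n\big)_iX_i .
\]
The function $m-n$ vanishes at $x$, so
\begin{equation}\label{eq:hess}
Hu_0(x)(\xi)=P_\lambda(\xi)+\tfrac12(\Gamma-\lambda)[dm_x\xi].
\end{equation}
The map $dm_x:\C^2\to n^\perp$ has kernel $\C x$, and it is complex linear for a suitable isometric identification $n^\perp\cong\C$. Indeed, at $x=(0,1)$ it is $(z,w)\mapsto2z$, and the general case follows from $SU(2)$-equivariance.

The form $\Gamma$ restricted to $n^\perp$ has trace $n_2^2-n_1^2$ and determinant $-n_3^2$. Its eigenvalues are therefore $b$ and $-a$, with $a,b\in[0,1]$ and
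\begin{equation}\label{eq:ab}
2n_1^2=(1+a)(1-b),\qquad 2n_2^2=(1-a)(1+b),\qquad n_3^2=ab .
\end{equation}
We have $a=b=0$ exactly on $Z$. Off $Z$ the two eigenvalues are distinct, so $a$ and $b$ are smooth there.

Take $\lambda=(b-a)/2$ in \eqref{eq:hess}. Then $\Gamma-\lambda$ is trace free on $n^\perp$, and we obtain
\[
Hu_0(x)=P+\re Q .
\]
Here $P=P_{(b-a)/2}$ is Hermitian, $Q=Q_x$ is the square of a complex linear form vanishing at $x$, and $|Q(\xi)|=\frac14(a+b)|dm_x\xi|^2$. Comparing with \eqref{eq:hess} for $\lambda=b$ and $\lambda=-a$ gives
\begin{equation}\label{eq:Ppm}
\begin{aligned}
P+|Q|=P_{b}&=\tfrac12(3b-a)X_0+(1-b)n_1X_1-(1+b)n_2X_2-bn_3X_3,\\
P-|Q|=P_{-a}&=\tfrac12(b-3a)X_0+(1+a)n_1X_1-(1-a)n_2X_2+an_3X_3 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:Q}
The map $x\mapsto Q_x$ is an injective immersion on $\PP\setminus Z$.
\end{lemma}

\begin{proof}
Off $Z$, the kernel of $Q_x$ is $\C x$. Since $u_0(e^{it}x)=u_0(x)$, we have $Q_{e^{it}x}=e^{-2it}Q_x$. These two facts give injectivity.

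Suppose that $\dot Q=0$ along a vector $\dot x$ tangent to $S^3$. Differentiating the bilinear identity $Q_x(x,\cdot)=0$ gives $\dot x\in\C x$, so $\dot x=isx$ with $s\in\R$. Then $0=\dot Q=-2isQ$, and $s=0$.
\end{proof}

\subsection*{A convex function}

On $[0,1]^2$ define
\[
\Phi(a,b)=3ab-\tfrac12(a^2+b^2)+\tfrac23\big[(1+a)(1-b)\big]^{3/2}+\tfrac23\big[(1-a)(1+b)\big]^{3/2}.
\]
By \eqref{eq:ab},
\begin{equation}\label{eq:gradPhi}
\begin{aligned}
\Phi_a&=3b-a+\sqrt2\,\big((1-b)|n_1|-(1+b)|n_2|\big),\\
\Phi_b&=3a-b-\sqrt2\,\big((1+a)|n_1|-(1-a)|n_2|\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:Phi}
On $[0,1)^2\setminus\{(0,0)\}$, the matrix $D^2\Phi$ is positive definite and has positive entries.
\end{lemma}

\begin{proof}
Put $p=1+bt$, $q=1-at$ and $k_\gamma(t)=p^\gamma q^{1-\gamma}$. Then
\[
k_\gamma''=\gamma(\gamma-1)(a+b)^2p^{\gamma-2}q^{-\gamma-1},\qquad
J_\gamma:=k_\gamma(1)+k_\gamma(-1)-2=\int_{-1}^1(1-|t|)\,k_\gamma''\,dt .
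\]
Direct differentiation gives $\Phi_{aa}=\frac12J_{3/2}$, $\Phi_{ab}=-\frac32J_{1/2}$ and $\Phi_{bb}=\frac12J_{-1/2}$. Hence
\[
D^2\Phi=\frac38(a+b)^2\int_{-1}^1\frac{1-|t|}{(pq)^{5/2}}
\begin{pmatrix}p^2&pq\\ pq&q^2\end{pmatrix}dt .
\]
The lemma follows because $p,q>0$ and $p/q$ is not constant.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:quartic}}

\emph{Two points.} Suppose that $Hu_0(x)-Hu_0(y)$ is not mixed. After exchanging the points if necessary, it is nonnegative on $\cN$. In this proof $\Delta$ denotes the value of a quantity at $x$ minus its value at $y$.

The cone $\cN$ is invariant under $\xi\mapsto e^{it}\xi$. Minimizing over $t$ gives
\begin{equation}\label{eq:PQ}
\Delta P\ \ge\ |\Delta Q|\ \ge\ \big|\Delta|Q|\big|\qquad\text{on }\cN .
\end{equation}
Thus $\Delta(P\pm|Q|)\ge0$ on $\cN$. The Hopf map sends $\cN\setminus\{0\}$ onto the circle $\{m_3=0\}$, so \eqref{eq:Ppm} yields
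\begin{equation}\label{eq:two}
\begin{aligned}
\Delta(3b-a)&\ge2\,\big|\Delta\big((1-b)n_1,\ (1+b)n_2\big)\big|,\\
\Delta(b-3a)&\ge2\,\big|\Delta\big((1+a)n_1,\ (1-a)n_2\big)\big|,
\end{aligned}
\end{equation}
with the Euclidean norm of $\R^2$ on the right. Adding these inequalities, and also comparing each with \eqref{eq:gradPhi}, we get
\begin{equation}\label{eq:three}
\Delta b\ge\Delta a,\qquad \Delta\Phi_a\ge0,\qquad\Delta\Phi_b\le0 .
\end{equation}

We claim that $\Delta a=\Delta b=0$. If $b=1$ at both points, then $|n_2|=\sqrt{1-a}$, and the first line of \eqref{eq:two} gives
\[
-\Delta a\ge4\big|\Delta\sqrt{1-a}\big|\ge2|\Delta a|.
\]
So $\Delta a=0$. If $a=1$ at both points, the second line gives $\Delta b=0$ in the same way.

In the remaining case, suppose that the two values of $(a,b)$ differ. The open segment between them lies in $[0,1)^2\setminus\{(0,0)\}$. Let $G$ be the average of $D^2\Phi$ over this segment. It is finite, because $D^2\Phi$ has at worst inverse square root singularities at the endpoints. We have
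\[
\begin{pmatrix}\Delta a\\ \Delta b\end{pmatrix}=G^{-1}\begin{pmatrix}\Delta\Phi_a\\ \Delta\Phi_b\end{pmatrix}.
\]
By Lemma~\ref{lem:Phi}, $G^{-1}$ has positive diagonal entries and negative off-diagonal entries. Hence \eqref{eq:three} gives $\Delta a\ge0\ge\Delta b\ge\Delta a$. This contradiction proves the claim.

Now \eqref{eq:two} gives $\Delta n_1=\Delta n_2=0$. By \eqref{eq:Ppm}, $\Delta P=0$ on $\cN$, and then $\Delta Q=0$ on $\cN$ by \eqref{eq:PQ}. Since $\cN$ contains the real plane $\R^2\subset\C^2$, it follows that $Q_x=Q_y$. If $a+b>0$, Lemma~\ref{lem:Q} gives $x=y$ in $\PP$. If $a=b=0$, then $x$ and $y$ lie on the same $Z_j$.

\smallskip
\emph{The diagonal.} Let $x\notin Z$, and suppose that the derivative of $Hu_0$ along a tangent vector $\dot x$ is nonnegative on $\cN$. We must show that $\dot x=0$. The inequalities \eqref{eq:PQ} and \eqref{eq:two} hold with $\Delta$ replaced by the derivative along $\dot x$.

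If $a,b<1$, then $n_1n_2\neq0$, so \eqref{eq:three} holds as well. The argument above with $G=D^2\Phi(a,b)$ gives $\dot a=\dot b=0$.

If $b=1$, then $\dot b=0$ because $b$ is maximal. Differentiating \eqref{eq:ab} gives $\dot a=-2n_2\dot n_2$. The first line of \eqref{eq:two} then gives $-\dot a\ge4|\dot n_2|\ge2|\dot a|$, so $\dot a=0$. The case $a=1$ is symmetric.

Thus $\dot a=\dot b=0$ in every case. As before, we get $\dot n_1=\dot n_2=0$, then $\dot P=0$ on $\cN$, and then $\dot Q=0$. Lemma~\ref{lem:Q} gives $\dot x=0$. \qed

\section{Rotating the cubic term}\label{sec:turn}

The real rotations $SO(2)\subset SU(2)$ preserve $X_0$ and $B$ and rotate the pair $(X_1,X_2)$. For each $j$ we use such a rotation to choose \emph{adapted coordinates}, again called $(z,w)$, in which $Z_j=\{z=0\}$ and $u_0=\pm X_1X_2/X_0$. The functions
\[
\zeta=z/w\in\C,\qquad \tau=\bar w/w\in S^1
\]
identify $\PP\setminus\{w=0\}$ with $\C\times S^1$. Let $T_j(s)=\{|\zeta|\le s\}$ be the corresponding closed tube around $Z_j$. Since $X_1=X_0-2|z|^2$,
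\begin{equation}\label{eq:local}
u_0=\pm X_2+\re\big(c_0(|\zeta|)\,Y\big),\qquad Y=\frac{z^2\bar z}{w},\qquad c_0(s)=\mp\frac{4}{1+s^2}.
\end{equation}
We shall change the coefficient of $Y$ to $4i$ near $Z_j$. We begin with a constant coefficient.

\begin{lemma}\label{lem:model}
Let $L=\re(cY)$ with $c\in\C\setminus\{0\}$. Every pair $(x,y)$ in $\PP\setminus\{w=0\}$ with $\zeta(x)\ne0$ is good for $HL$.
\end{lemma}

\begin{proof}
We compute
\[
L_{w\bar w}=0,\qquad L_{ww}=c\,\zeta|\zeta|^2\tau,\qquad L_{zw}=-c\,|\zeta|^2\tau .
\]
The map $(L_{ww},L_{zw})$ vanishes exactly on $\{\zeta=0\}$. It is an injective immersion elsewhere, because there we can recover $\zeta=-L_{ww}/L_{zw}$ and then $\tau$.

Let $M$ be $HL(x)-HL(y)$ if $x\ne y$, and a derivative of $HL$ along a nonzero tangent vector if $x=y$. Then $M_{w\bar w}=0$ and $(M_{ww},M_{zw})\neq(0,0)$. Suppose that $M$ does not change sign on $\cN$. The cone $\cN$ contains $(sw,w)$ for all $s\in\R$ and $w\in\C$, and
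\[
M(sw,w)=\re(M_{ww}w^2)+2s\big(\re(M_{zw}w^2)+|w|^2\re M_{z\bar w}\big)+O(s^2).
\]
Taking $s=0$ gives $M_{ww}=0$. The coefficient of $s$ must then vanish for every $w$, which gives $M_{zw}=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:slow}
There is $\eta\in(0,1)$ with the following property. Let $\rho>0$, and let $c:[0,2\rho]\to\C$ be smooth and constant near $0$, with
\begin{equation}\label{eq:slow}
2\le|c|\le4,\qquad |(s\partial_s)^ic|\le\eta\quad(i=1,2,3).
\end{equation}
Put $f=\re(c(|\zeta|)Y)$. Then every pair of points of $\{|\zeta|\le\rho\}$, not both on $\{\zeta=0\}$, is good for $Hf$.
\end{lemma}

\begin{proof}
On the set $|w|=1$, $|z|\le2$, derivatives of order $i\le2$ of $c(|\zeta|)$ are $O(|z|^{-i})$, and those of $Y$ are $O(|z|^{3-i})$. So \eqref{eq:slow} with $\eta\le1$ implies, with an absolute constant $C$,
\begin{equation}\label{eq:small}
|Hf|\le C|\zeta|\qquad\text{for }|\zeta|\le\min(2,2\rho).
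\end{equation}

Suppose that the lemma fails. Then there are $\eta_\nu\to0$, corresponding $\rho_\nu,c_\nu,f_\nu$, and pairs $(x_\nu,y_\nu)$ that are not good. We may order each pair so that $|\zeta(y_\nu)|\le|\zeta(x_\nu)|=s_\nu\in(0,\rho_\nu]$.

The linear map $(z,w)\mapsto(s_\nu z,w)$ preserves $\cN$. Composing with it, and multiplying by a nonzero constant, therefore preserves goodness of corresponding pairs. Thus
\[
\tilde f_\nu(z,w)=s_\nu^{-3}f_\nu(s_\nu z,w)=\re\big(c_\nu(s_\nu|\zeta|)Y\big)
\]
is defined for $|\zeta|\le2$ and has a pair $(\tilde x_\nu,\tilde y_\nu)$ that is not good, with $|\zeta(\tilde y_\nu)|\le|\zeta(\tilde x_\nu)|=1$.

Pass to a subsequence along which these pairs converge and $c_\nu(s_\nu)\to c\ne0$. By \eqref{eq:slow}, $c_\nu(s_\nu\,\cdot)\to c$ in $C^3$ on compact subsets of $(0,2]$. Hence $H\tilde f_\nu\to H\re(cY)$ in $C^1$ on compact subsets of $\{0<|\zeta|\le2\}$. The rescaled coefficients still satisfy \eqref{eq:slow}, so by \eqref{eq:small} the convergence is uniform on all of $\{|\zeta|\le2\}$. Lemmas~\ref{lem:model} and~\ref{lem:stable} now show that $(\tilde x_\nu,\tilde y_\nu)$ is good for large $\nu$, a contradiction.
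\end{proof}

\begin{proposition}\label{prop:turn}
There is an even $2$-homogeneous function $u_1\in C^\infty(\R^4\setminus\{0\})$ such that every pair outside $\bigcup_jZ_j\times Z_j$ is good for $Hu_1$, and
\[
u_1=\pm X_2-4\im Y
\]
near each $Z_j$, in adapted coordinates.
\end{proposition}

\begin{proof}
Fix $\rho\le\frac14$ so small that the tubes $T_j(2\rho)$ are disjoint and $|(s\partial_s)^ic_0|\le\eta/2$ on $[0,2\rho]$ for $i=1,2,3$. Fix a smooth $\chi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $0<\sigma<\rho/2$ put
\[
c(s)=4i\,\chi(s)+(1-\chi(s))\,c_0(s),\qquad \chi(s)=\chi_0\big(\ell^{-1}\log(s/\sigma)\big).
\]
Since $c_0$ is real and $3\le|c_0|\le4$ on $[0,2\rho]$, we have $2\le|c|\le4$. For a large constant $\ell$, independent of $\sigma$, all of \eqref{eq:slow} holds. Define $u_1$ by replacing $c_0$ with $c$ in \eqref{eq:local} on each $T_j(2\rho)$, and put $u_1=u_0$ elsewhere. Then $u_1=u_0$ outside the tubes $T_j(\sigma)$, and $|Hu_1-Hu_0|\le C\sigma$ everywhere, as in \eqref{eq:small}.

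Consider a pair outside $\bigcup_jZ_j\times Z_j$. If both points lie in one $T_j(\rho)$, it is good by Lemma~\ref{lem:slow}. If neither point lies in $\bigcup_jT_j(\sigma)$, it is good by Proposition~\ref{prop:quartic}. Otherwise, up to order, it belongs to the compact set
\[
\bigcup_jT_j(\rho/2)\times\big(\PP\setminus\operatorname{int}T_j(\rho)\big).
\]
This set does not depend on $\sigma$, and $Hu_0(x)-Hu_0(y)$ is mixed at each of its points. For small $\sigma$ the same is true of $Hu_1(x)-Hu_1(y)$.
\end{proof}

\section{The logarithmic correction}\label{sec:cap}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
Choose disjoint open tubes $O_j\supset Z_j$ so that the formula of Proposition~\ref{prop:turn} holds near their closures. Choose a smooth, positive, even, $1$-homogeneous function $r$ on $\R^4\setminus\{0\}$ that equals $|w|$ over each $O_j$, in adapted coordinates. For $\varepsilon>0$ put
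\[
v=u_1+\varepsilon B\log r,\qquad K^\varepsilon=Hv|_{S^3}.
\]
Then $K^\varepsilon\to Hu_1$ in $C^1(\PP)$ as $\varepsilon\to0$. By Proposition~\ref{prop:turn} and Lemma~\ref{lem:stable}, we can fix $\varepsilon>0$ so that all pairs in the compact set $(\PP\times\PP)\setminus\bigcup_jO_j\times O_j$ are good for $K^\varepsilon$.

Over $O_j$ we have $v=\pm X_2+\im f$, where
\[
f=\varepsilon z\bar w\log|w|^2-4\,\frac{z^2\bar z}{w}.
\]
We compute $f_{w\bar w}=\varepsilon z/w$ and $f_{z\bar z}=-8z/w$. Therefore
\begin{equation}\label{eq:harmonic}
\varepsilon\,v_{z\bar z}+8\,v_{w\bar w}=0\qquad\text{over }O_j .
\end{equation}
Also $(\bar f)_{zz}=(\bar f)_{zw}=0$, so
\begin{equation}\label{eq:embed}
2i\,v_{zw}=f_{zw}=(\varepsilon+8|\zeta|^2)\,\tau,\qquad 2i\,v_{zz}=f_{zz}=-8\,\bar\zeta\,\tau .
\end{equation}
The first formula determines $\tau$ smoothly, and the second then determines $\zeta$. Thus $(v_{zw},v_{zz})$ is an injective immersion on all of $O_j$, including $Z_j$.

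Let $M$ be the difference of the values of $K^\varepsilon$ at two distinct points of $O_j$, or its derivative along a nonzero tangent vector at a point of $O_j$. By \eqref{eq:harmonic} and \eqref{eq:embed},
\[
\varepsilon M_{z\bar z}+8M_{w\bar w}=0,\qquad (M_{zw},M_{zz})\ne(0,0).
\]
The second property shows that $M$ does not vanish identically on $\cN$: otherwise its complex quadratic part would vanish on $\R^2$, and hence everywhere. The torus
\[
\big\{e^{it}(\sqrt\varepsilon\cos\phi,\ \sqrt8\sin\phi):\ t,\phi\in\R\big\}\subset\cN
\]
meets every ray of $\cN$. The average of $M$ over $t$ and $\phi$ is $\frac12(\varepsilon M_{z\bar z}+8M_{w\bar w})=0$. Hence $M$ is mixed.

All pairs are therefore good for $K^\varepsilon$. Now $v/\varepsilon=U+B\log|x|$, where
\[
U=u_1/\varepsilon+B\log(r/|x|)
\]
is even, $2$-homogeneous and smooth away from $0$. By Lemma~\ref{lem:stable}, we may replace $U|_{S^3}$ by a sufficiently close $C^3$ approximation by an even polynomial. Multiplying the homogeneous parts of that polynomial by powers of $|x|^2$ puts the new $U$ in the form $W/|x|^{2k-2}$.
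\end{proof}

\section{Replacing the logarithm}\label{sec:power}

Fix $U$ and $K$ from Proposition~\ref{prop:log}. We treat both parts of Theorem~\ref{thm:main} together. Let $R_\theta(z,w)=(e^{i\theta}z,w)$. Define a group $\Theta$, an action $g_\theta$ of it on functions, and a form $A$, as follows:
\[
\begin{array}{llll}
\text{case (a):}&\Theta=\R,& g_\theta f=e^{-\theta}f,& A=-X_3;\\[2pt]
\text{case (b):}&\Theta=\R/2\pi\mathbb Z,& g_\theta f=f\circ R_\theta,& A=-X_2 .
\end{array}
\]
In both cases $g_\theta$ preserves the set of indefinite forms, and $\frac{d}{d\theta}g_\theta A\big|_{\theta=0}=B$. The function in the theorem is
\[
u(x)=\big(g_{\delta\log|x|}(U+\delta^{-1}A)\big)(x).
\]
As $\delta\to0$, we have $u-\delta^{-1}A\to U+B\log|x|$ in $C^\infty_{\rm loc}(\R^4\setminus\{0\})$. Hence
\[
K_\delta:=Hu|_{S^3}-\delta^{-1}A\ \longrightarrow\ K\qquad\text{in }C^1(\PP).
\]
Define $\Psi:\Theta\times\PP\to\cS$ by
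\[
\Psi(\theta,y)=g_\theta\big(\delta^{-1}A+K_\delta(y)\big).
\]
For $|y|=1$, the form $\Psi(\delta t,y)$ equals $Hu(e^ty)$ in case (a) and $Hu(e^tR_{-\delta t}y)$ in case (b). So the image $\Sigma$ of $\Psi$ is exactly $\{Hu(x):x\ne0\}$.

\begin{lemma}\label{lem:Sigma}
For small $\delta>0$ the following holds. In case (b), $\Sigma$ is a compact smooth four-dimensional submanifold of $\cS$. In case (a), it is the cone, without its vertex, over a compact smooth submanifold of the unit sphere of $\cS$. In both cases there is $c>0$ such that
\begin{equation}\label{eq:hyp}
\lambda_{\max}(M-M')\ge c\,|M-M'|\qquad\text{for all }M,M'\in\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cC$ be the set of indefinite forms. We first show that every pair is $\cC$-good for $\Psi$. Using the group action and exchanging the two points, it suffices to consider pairs $((\delta t,y),(0,y'))$ with $t\ge0$, and with $\delta t\le\pi$ in case (b).

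Choose $C$ with $|K_\delta|\le C$ for all small $\delta$. Put $t_0=4C+1$ and assume $\delta\le1/t_0$. With $\theta=\delta t$,
\[
\Psi(\theta,y)-\Psi(0,y')=\delta^{-1}(g_\theta A-A)+\big(g_\theta K_\delta(y)-K_\delta(y')\big).
\]
The second term has norm at most $2C$. The form $g_\theta A-A$ has eigenvalues $\pm\mu$, where $\mu=1-e^{-\theta}$ in case (a) and $\mu=2\sin(\theta/2)$ in case (b). In both cases $\mu\ge\frac12\min(\theta,1)$. If $t\ge t_0$, then $\mu/\delta\ge t_0/2>2C$, and the difference is indefinite.

For $0\le t\le t_0$ we use the convergence
\[
\Psi(\delta t,y)-\delta^{-1}A\ \longrightarrow\ tB+K(y)\qquad\text{in }C^1_{\rm loc}(\R\times\PP).
\]
Consider a difference of values of the limit map at distinct points, or its derivative along a nonzero vector. By Proposition~\ref{prop:log}, it is either mixed or a nonzero multiple of $B$, so it is indefinite. Lemma~\ref{lem:stable} now covers all pairs with $0\le t\le t_0$ when $\delta$ is small.

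In particular $\Psi$ is an injective immersion. This gives the description of $\Sigma$ in case (b). In case (a), $\Psi=-\partial_\theta\Psi$ never vanishes, and $y\mapsto\Psi(0,y)/|\Psi(0,y)|$ is an injective immersion of $\PP$. This gives the description in case (a).

Finally, consider the normalized differences $(M-M')/|M-M'|$ of distinct points of $\Sigma$. Any limit of them is a normalized difference or a unit tangent vector of $\Sigma$. In case (a) this includes the situation where $|M|/|M'|$ tends to $0$ or $\infty$, since the limit is then a radial tangent vector. So their closure is a compact set of indefinite forms, and \eqref{eq:hyp} follows.
\end{proof}

\section{The operator}\label{sec:operator}

The next lemma is a version of the extension principle of \cite{NV1}. The formula for $F_1$ in its proof is the one used in \cite{Chu}.

\begin{lemma}\label{lem:ext}
Let $\Sigma$ be as in Lemma~\ref{lem:Sigma}. There is a uniformly elliptic $F$ that vanishes on $\Sigma$. In the compact case $F\in C^\infty(\cS)$. In the conical case $F$ is positively $1$-homogeneous and smooth on $\cS\setminus\{0\}$.
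\end{lemma}

\begin{proof}
Put
\[
F_1(M)=\inf_{N\in\Sigma}\Big(\tr(M-N)+\frac2c\,\lambda_{\max}(M-N)\Big).
\]
Since $|\tr N|\le2|N|$ on $\cS$, \eqref{eq:hyp} shows that $F_1=0$ on $\Sigma$. The functions in the infimum have common Lipschitz and ellipticity constants. Hence $F_1$ is finite and uniformly elliptic.

It remains to smooth $F_1$ without changing it on $\Sigma$. Let $h(M)=1$ in the compact case and $h(M)=|M|$ in the conical case, and put $d=\dist(\cdot,\Sigma)/h$. In the conical case $F_1$ is positively $1$-homogeneous, and each step below preserves this property.

\emph{Near $\Sigma$.} By \eqref{eq:hyp}, each tangent space of $\Sigma$ meets the cone of nonnegative forms only at $0$. By the separation theorem, it has a positive definite normal vector. A partition of unity gives a smooth normal field $E$ on $\Sigma$ with positive definite values, which we take $0$-homogeneous in the conical case. Let $\pi$ be the nearest point projection onto $\Sigma$, and put
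\[
F_2(M)=\big\langle E(\pi M),\,M-\pi M\big\rangle .
\]
On $\Sigma$ we have $F_2=0$ and $DF_2=E$. So there are $d_0,\lambda,\Lambda>0$ such that $F_2$ is smooth on $\{d<2d_0\}$, with $\lambda I\le DF_2\le\Lambda I$ there, and $F_1$ satisfies the same bounds almost everywhere.

For any $\eta>0$ there is a smooth cutoff $\chi:[0,\infty)\to[0,1]$ with $|s\chi'(s)|\le\eta$, which equals $1$ on some interval $[0,3d_1]$ and vanishes for $s\ge d_0$. Put
\[
F_3=\chi(d)F_2+(1-\chi(d))F_1 .
\]
On $\{d\le d_0\}$ we have $|F_2-F_1|\le Chd$ and $|Dd|\le C/h$. Thus $DF_3$ differs from a convex combination of $DF_1$ and $DF_2$ by at most $C\eta$. Fix $\eta$ so small that $F_3$ is uniformly elliptic. It vanishes on $\Sigma$ and is smooth on $\{d<3d_1\}$.

\emph{Away from $\Sigma$.} Let $\varphi$ be a standard mollifier on $\cS$, and put
\[
F_4(M)=\int F_3\big(M+\sigma h(M)N\big)\,\varphi(N)\,dN .
\]
This function is smooth where $h>0$. It satisfies $|F_4-F_3|\le C\sigma h$, and $DF_4$ is within $C\sigma$ of an average of values of $DF_3$. Take a smooth cutoff $\tilde\chi$ equal to $1$ on $[0,d_1]$ and to $0$ on $[2d_1,\infty)$. For small $\sigma$, the function
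\[
F=\tilde\chi(d)F_3+(1-\tilde\chi(d))F_4
\]
has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta_0<1$ so small that Lemma~\ref{lem:Sigma} holds for $\delta<\delta_0$ in both cases. Take $F$ from Lemma~\ref{lem:ext} and replace $F(M)$ by $F(M/2)$. Then $F(D^2u)=0$ classically in $\R^4\setminus\{0\}$. Moreover $u\in C^1(\R^4)$, because $|u|/|x|+|\nabla u|$ is $O(|x|^{1-\delta})$ in case (a) and $O(|x|)$ in case (b).

We check the equation at the origin by a standard perturbation argument, as in \cite{Chu}. Let $\phi\in C^2$ touch $u$ from below at $0$. For $\eta>0$ and small $\sigma>0$, the function
\[
u-\phi+\eta|x|^2-\sigma x_1
\]
has a local minimum at a point $x_\sigma$ with $|x_\sigma|\le\sigma/\eta$. Its gradient at $0$ is nonzero, so $x_\sigma\ne0$. Hence
\[
F\big(D^2\phi(x_\sigma)-2\eta I\big)\le F\big(D^2u(x_\sigma)\big)=0 .
\]
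Letting $\sigma\to0$ and then $\eta\to0$ gives $F(D^2\phi(0))\le0$. Test functions touching from above are treated in the same way. Thus $u$ is a viscosity solution in $\R^4$.

In case (a), $D^2u$ is homogeneous of degree $-\delta$ and never vanishes. So $|D^2u|$ is comparable to $|x|^{-\delta}$, and $|D^2u|\ge\kappa$ in the punctured unit ball for some $\kappa>0$. Let $\psi$ be a smooth cutoff on $\cS$, equal to $1$ near $0$ and supported in $\{|M|<\kappa\}$. Let $F^\sigma$ be the usual mollification of $F$ at scale $\sigma$. For small $\sigma$, the operator $\psi F^\sigma+(1-\psi)F$ is $C^\infty$ and uniformly elliptic, and it agrees with $F$ on $\{|M|\ge\kappa\}$. By the preceding paragraph, $u$ is a viscosity solution for this operator in the unit ball.

In case (b), $D^2u$ is bounded because $\Sigma$ is compact. We have $u(e^{2\pi/\delta}x)=e^{4\pi/\delta}u(x)$. If $u$ had a second order Taylor expansion at $0$, this identity would force $u$ to be a quadratic form. That is impossible, since $\Sigma$ has dimension four.
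\end{proof}

\end{document}
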